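\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{qn}{Question}

\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[CAT(0) 2-complexes have finite Assouad--Nagata dimension]{Two-dimensional CAT(0) complexes have finite Assouad--Nagata dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Assouad--Nagata dimension is the variant of Gromov's asymptotic dimension in which the diameter of the sets in a cover must be linear in the scale.

We prove that every two-dimensional piecewise Euclidean CAT(0) complex with finitely many shapes of cells has Assouad--Nagata dimension at most 10. The angles of the cells are arbitrary, and the complex need not be locally finite. It follows that groups acting geometrically on such complexes have finite asymptotic dimension and finite Assouad--Nagata dimension. This answers a question of Blufstein, Chepoi, Gui and Osajda.
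\end{abstract}
\maketitle

\section{Introduction}

\subsection{Asymptotic dimension and Assouad--Nagata dimension}

Let $X$ be a metric space. The \emph{$r$-components} of a set $A\subseteq X$ are the classes of the equivalence relation on $A$ generated by the pairs of points at distance at most $r$. A function $D$ is an \emph{$n$-dimensional control function} for $X$ if, for each $r>0$, one can cover $X$ by $n+1$ sets whose $r$-components have diameter at most $D(r)$. The least $n$ for which such a function exists is the \emph{asymptotic dimension} of $X$~\cite{Gr93}. The least $n$ for which one can take $D(r)=Cr$, with $C$ constant, is the \emph{Assouad--Nagata dimension} of $X$~\cite{As82,LS05}. A finitely generated group is given a word metric.

Finiteness of the second invariant is strictly stronger than finiteness of the first, even for groups~\cite{Now07}, and it has quantitative consequences. For instance, a group of finite Assouad--Nagata dimension has Hilbert space compression 1~\cite{Gal08}, and a complete CAT(0) space of finite Assouad--Nagata dimension is an absolute Lipschitz retract~\cite{LS05}.

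\subsection{Nonpositive curvature}

The known upper bounds for CAT(0) spaces rely on additional structure. Coxeter groups~\cite{DJ99}, buildings~\cite{DS09} and finite-dimensional CAT(0) cube complexes~\cite{Wr12} have finite asymptotic dimension, and the proofs use walls or apartments. In low dimension one can use planarity instead. Following Fujiwara and Papasoglu~\cite{FP21}, it was shown in~\cite{BBEGPS} and in~\cite{JL22} that planar geodesic spaces have Assouad--Nagata dimension at most 2. J\o rgensen and Lang~\cite{JL22} deduced that three-dimensional Hadamard manifolds have Assouad--Nagata dimension 3 (see also~\cite{PS26}).

These methods do not apply to a general CAT(0) complex of dimension two. For complexes made of equilateral triangles, Hoda and Osajda~\cite{HO18} proved Yu's property~A, which is weaker than finite asymptotic dimension. Recently Blufstein, Chepoi, Gui and Osajda~\cite{BCGO} studied the Assouad--Nagata dimension of systolic complexes with almost flat intervals, and they asked the following.

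\begin{qn}[Question 5.1 in~\cite{BCGO}]\label{qn:main}
Do groups acting geometrically on two-dimensional CAT(0) complexes have finite asymptotic dimension? Do they have finite Assouad--Nagata dimension?
\end{qn}

\subsection{Two-dimensional complexes}

All complexes in this paper are piecewise Euclidean: they are obtained by gluing convex Euclidean cells along isometries of faces. The isometry types of the cells are the \emph{shapes} of the complex. Our main result is the following.

\begin{thm}\label{thm:main}
Every two-dimensional CAT(0) complex with finitely many shapes has Assouad--Nagata dimension at most 10. Moreover, it has a 10-dimensional control function $r\mapsto Cr$ in which $C$ depends only on the set of shapes.
\end{thm}

If a group acts properly and cocompactly on a complex by cellular isometries, then the complex has finitely many shapes and is quasi-isometric to the group. So both parts of Question~\ref{qn:main} have a positive answer.

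\begin{corollary}
Every group acting geometrically on a two-dimensional CAT(0) complex has asymptotic dimension and Assouad--Nagata dimension at most 10.
\end{corollary}

Some assumption on the shapes is necessary. Give each edge of a cubic graph of girth $g$ the length $2\pi/g$. The Euclidean cone over this graph is a two-dimensional CAT(0) space, and it contains a uniformly bi-Lipschitz copy of the graph with its combinatorial metric truncated at $g$. Cubic graphs of growing girth do not have property~A~\cite{Wi11}, so these cones have no common control function.

\subsection{Outline of the paper}

In Section~\ref{sec:red} we reduce Theorem~\ref{thm:main} to a statement about spheres. In Section~\ref{sec:spheres} we show that spheres are graphs, and that a ball far outside a sphere projects onto a subtree of small curvature.

Two difficulties remain. The first is that these trees branch, and we need to choose consistently a few directions in each of them. In Section~\ref{sec:branch} we use the finiteness of the set of shapes to put a probability measure on each tree, which varies slowly with the ball (Lemma~\ref{lem:measure}). The second is that we need to place well-spaced marks along the chosen directions, by a rule which only sees a length proportional to the spacing. Such rules are constructed in Section~\ref{sec:mark}, by an induction on the scale and on the radius which loses nothing in the constants (Theorem~\ref{thm:marking}). In Section~\ref{sec:cover} we combine the measures and the marks to cover the spheres. Section~\ref{sec:ccl} contains open problems.

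\section{Reduction to spheres}\label{sec:red}

\subsection{Terminology}

We refer to~\cite{BH99} for the standard properties of CAT(0) spaces, such as the convexity of the metric, the first variation formula and the link condition. The link of a point of a two-dimensional CAT(0) complex is a metric graph whose cycles have length at least $2\pi$. Balls $B(x,r)$ are closed, and $\ell$ denotes length.

Let $X$ be as in Theorem~\ref{thm:main}. After a subdivision we may assume that $X$ is simplicial. By a \emph{constant} we mean a number that depends only on the set of shapes. The finite sums of angles of shapes form a closed discrete subset of $\R$, so we can fix a constant $0<\theta<1/100$ such that
\begin{equation}\label{eq:gap}
\text{no nonempty sum of angles of shapes lies in }(0,10\theta]\cup[\pi-10\theta,\pi)\cup(\pi,\pi+10\theta].
\end{equation}

\begin{obs}
It is enough to prove Theorem~\ref{thm:main} for locally finite complexes.
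\end{obs}

\begin{proof}
By compactness, $X$ has a given control function as soon as each finite set $F\subseteq X$ has it. Let $Z$ be a finite connected subcomplex containing the geodesics between points of $F$, and let $Z'\supseteq Z$ be a finite connected subcomplex in which the loops of $Z$ are null-homotopic. The links of $Z'$ are subgraphs of the links of $X$, so the universal cover of $Z'$ is a locally finite CAT(0) complex, whose shapes are shapes of $X$. It contains a lift of $Z$ and its map to $X$ is 1-Lipschitz. Hence it contains an isometric copy of $F$.
\end{proof}

From now on $X$ is locally finite. We fix a vertex $o$, and call $h(x)=d(o,x)$ the \emph{height} of $x$. Let $S_t=h^{-1}(t)$. For $h(x)\ge t$, let $\pi_t(x)$ be the point of height $t$ on $[o,x]$. The map $\pi_t$ is 1-Lipschitz, since it is the nearest point projection onto a convex set.

\subsection{From spheres to the complex}

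The following result is proved in Section~\ref{sec:cover}.

\begin{thm}\label{thm:spheres}
There is a constant $C$ such that, for all $r>0$ and all $t>0$ outside a discrete set, $S_t$ has a cover by sets of diameter at most $Cr$ with the following properties. Each point lies in at most 10 of the sets, and for each $x\in S_t$ one of the sets contains $B(x,r)\cap S_t$.
\end{thm}

We combine it with a theorem of Brodskiy, Dydak, Levin and Mitra~\cite[Theorem 4.9]{BDLM}, in the quantitative form of~\cite[Theorem 2.1]{BBEGPS}. The same theorem is applied to distance functions in~\cite{BBEGPS,JL22}.

\begin{thm}[\cite{BDLM,BBEGPS}]\label{thm:bdlm}
Let $f$ be a 1-Lipschitz real function on a metric space, and let $a,b\ge1$. Suppose that for all $r,S>0$, the preimage of each interval of length $S$ is covered by $n+1$ sets whose $r$-components have diameter at most $ar+bS$. Then the space has an $(n+1)$-dimensional control function $r\mapsto Cr$, where $C$ depends only on $a$, $b$ and $n$.
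\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Theorem~\ref{thm:spheres}, replace each set $U$ by the set of $x\in S_t$ with $B(x,r)\cap S_t\subseteq U$. We obtain a cover such that every subset of $S_t$ of diameter at most $r$ meets at most 10 of its members. By~\cite[Proposition 2.5]{LS05}, such covers give a 9-dimensional control function $r\mapsto C'r$ for $S_t$, where $C'$ depends only on $C$.

Consider an annulus $h^{-1}([t_0,t_0+S])$. If $t_0\le r$, its diameter is at most $2r+2S$. Otherwise, pull back the cover of some $S_t$ with $t_0-r<t<t_0$ by $\pi_t$. This covers the annulus by 10 sets whose $r$-components have diameter at most $(C'+2)r+2S$. Theorem~\ref{thm:bdlm} now gives the result.
\end{proof}

\subsection{Small scales}

The next lemma provides the base case of our inductions.

\begin{lemma}\label{lem:small}
There are 1-Lipschitz functions $f_0,f_1,f_2:X\to\R$ and a constant $c\ge1$ with the following property. If $0<\rho\le1/c$ and each $f_i$ varies by at most $\rho$ along a path, then the path has diameter at most $c\rho$.
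\end{lemma}

\begin{proof}
In the barycentric subdivision of $X$, let $b_i(x)$ be the coordinate of $x$ at the barycentre of dimension $i$. Let $f_i$ be a small constant multiple of $b_i$. Suppose that each $b_i$ varies by at most $\rho'<1/6$ along a path. Let $\sigma$ be the simplex spanned by the vertices at which the first point of the path has coordinate more than $\rho'$. These coordinates never vanish along the path. So each point of the path lies in a simplex containing $\sigma$, and its coordinates are within $O(\rho')$ of those of a fixed point of $\sigma$. The lemma follows, as there are finitely many shapes.
\end{proof}

\section{The geometry of spheres}\label{sec:spheres}

\subsection{Spheres as graphs}

The function $h$ is convex and $h^2$ is strictly convex. So on each simplex $h$ has a unique minimum, and it increases strictly along the segments issuing from it. On a triangle the minimum lies on the boundary. Subdivide each edge at its minimum, and subdivide each triangle by coning from its minimum. In the resulting triangulation $X'$, the height is strictly monotone on each edge. The angles of $X'$ may be very small, but an edge of $X'$ which lies in three or more triangles is contained in an edge of $X$.

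A level $t>0$ is \emph{regular} if no vertex of $X'$ has height $t$. The other levels form a discrete set. For regular $t$, the sphere $S_t$ is a finite graph. Its vertices are its intersections with the edges of $X'$. Its edges are its intersections with the triangles of $X'$, and they are convex arcs, orthogonal to the geodesics to $o$. We identify an edge of $S_t$ with the triangle that contains it.

Let $m$ be a vertex of $S_t$, lying on the edge $e$ of $X'$. Let $\alpha(m)\in[0,\pi/2)$ be the angle between $[m,o]$ and the downward direction of $e$. If $\alpha(m)>0$, then $[m,o]$ starts inside one of the triangles containing $e$, which we call the \emph{parent} at $m$. If $\alpha(m)=0$ there is no parent. The convex function $h|_e$ is differentiable with slope $\cos\alpha$, so $\alpha$ is continuous along $e$. If $\alpha$ vanishes at one interior point of $e$, then it vanishes at all of them. Otherwise the parent is the same at all of them, since geodesics depend continuously on their ends.

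For a triangle $\tau$ containing $e$, put $a(m,\tau)=-\alpha(m)$ if $\tau$ is the parent, and $a(m,\tau)=\alpha(m)$ otherwise. The arc $S_t\cap\tau$ leaves $m$ at angle $\pi/2$ from $[m,o]$, and hence at angle $\pi/2+a(m,\tau)$ from the upward direction of $e$.

A path in $S_t$ is \emph{tight} if it is locally injective. When the triangles crossed by a tight path $P$ are unfolded in the plane, $P$ becomes a locally convex curve. We denote its total curvature by $\kappa(P)$. This is the sum of the turning angles of its arcs and of the terms
\[
a(m,\tau)+a(m,\tau')\in\{0,2\alpha(m)\},
\]
one for each vertex $m$ at which $P$ passes from $\tau$ to $\tau'$.

We now give each edge $\tau$ of $S_t$ a weight $w(\tau)$. If one vertex of the triangle $\tau$ is below level $t$, then $w(\tau)$ is the angle at that vertex. If two are below, then $w(\tau)$ is minus the angle at the third one. By plane geometry, the arc in $\tau$ with ends $m$ and $m'$ turns by $w(\tau)-a(m,\tau)-a(m',\tau)$. Summing over the edges of a tight path $P$ from a vertex $m$ to a vertex $m'$, with first edge $\tau$ and last edge $\tau'$, we get
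\begin{equation}\label{eq:w}
0\le\kappa(P)=w(P)-a(m,\tau)-a(m',\tau').
\end{equation}
The graph, the weights and the parents do not change when $t$ varies in an interval of regular levels.

\begin{lemma}\label{lem:straight}
If $P$ is a tight path with $\kappa(P)\le\gamma\le1$, then its ends are at distance at least $(1-\gamma^2)\ell(P)$ in $X$.
\end{lemma}

\begin{proof}
Inscribe in $P$ a polygon $x_0x_1\dots x_k$ which passes through all the vertices of $S_t$ on $P$. Its angles in $X$ are its angles in the unfolding, so its exterior angles sum to at most $\gamma$. Let $\beta_0=0$ and $\beta_i=\pi-\angle_{x_i}(x_0,x_{i+1})$. The angles of a triangle sum to at most $\pi$, so $\angle_{x_{i+1}}(x_0,x_i)\le\beta_i$. Hence $\beta_{i+1}-\beta_i$ is at most the exterior angle at $x_{i+1}$, and $\beta_i\le\gamma$ for all $i$. By convexity and first variation, $d(x_0,x_{i+1})\ge d(x_0,x_i)+d(x_i,x_{i+1})\cos\gamma$. It remains to sum over $i$ and refine the polygon.
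\end{proof}

\subsection{Slow trees}

For $q,q'\in S_t$, the function $s\mapsto d(\pi_sq,\pi_sq')$ is convex on $[0,t]$ and vanishes at $0$. Let $\nu(q,q')$ be its left derivative at $t$. For $s<t$, convexity gives
\begin{gather}
\nu(\pi_sq,\pi_sq')\le\min\Bigl\{\nu(q,q'),\ \frac{d(q,q')}{t-s}\Bigr\},\label{eq:mono}\\
d(\pi_sq,\pi_sq')\ge d(q,q')-(t-s)\,\nu(q,q').\label{eq:survive}
\end{gather}
A compact subtree of $S_t$, whose leaves need not be vertices, is \emph{$\gamma$-slow} if $\kappa\le\gamma$ for all its arcs and $\nu\le\gamma$ for all its pairs of points. In a tree, $[q,q']$ denotes the arc from $q$ to $q'$, and $\ell(q,q')$ denotes its length.

\begin{lemma}\label{lem:ball}
Let $s$ be regular, $0<\gamma\le1$ and $R>0$. If $h(x)\ge s+20R/\gamma$, then $\pi_s(B(x,R))$ is a $\gamma$-slow tree.
\end{lemma}

\begin{proof}
We first show that $\pi_s(B)$ is a tree for every ball $B$ of radius $R$ on which $h>s+2R$. As $B$ is contractible, $\pi_s|_B$ lifts to the universal cover of a component of $S_s$. It is enough to show that two points $y_1,y_2\in B$ with the same projection $q$ have the same lift. For $y\in B$ we have $d(y_1,y)<d(q,y_1)$, so $\angle_q(y_1,y)<\pi/2$ and $\angle_q(o,y)>\pi/2$. Hence $h\ge s$ on the geodesic from $q$ to $y$. We can therefore cone the geodesic from $y_1$ to $y_2$ to the point $q$ and apply $\pi_s$. This contracts the projection of that geodesic with its ends fixed, as required.

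For distinct $y,y'\ne o$, put $\omega(y,y')=\pi-\angle_y(o,y')-\angle_{y'}(o,y)$. We use three properties of $\omega$.
\begin{enumerate}[(i)]
\item If $y,y'$ lie above level $s$ and have distinct projections $q,q'$, then $\omega(q,q')\le\omega(y,y')$. Indeed, the angles of the quadrilateral $qyy'q'$ sum to at most $2\pi$, and $\angle_q(y,q')\ge\pi-\angle_q(o,q')$, and similarly at $q'$.
\item For subsegments of a geodesic with disjoint interiors, the values of $\omega$ at their pairs of ends sum to at most its value at the ends of the geodesic. Indeed, write the one-sided derivatives of $h$ along the geodesic as $-\cos A$ with $A\in[0,\pi]$. Then $A$ is nondecreasing, and $\omega$ is its increase over the interior of a subsegment.
\item Up to two arbitrarily short end pieces, an arc of $S_s$ can be divided into subarcs for each of which $\kappa$ equals the value of $\omega$ at the ends. Take short subarcs with ends in the interiors of triangles, each lying in one triangle or centred at one vertex. The chord of such a subarc in the unfolding is a geodesic of $X$. The directions to $o$ at its ends are the inner normals, and the two angles between the chord and the tangents are acute and sum to $\kappa$.
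\end{enumerate}

Let $t=(s+h(x))/2$. Two distinct points $q,q'$ of $\pi_s(B(x,R))$ are the projections of points $y,y'\in\pi_t(B(x,R))$. By~\eqref{eq:mono}, applied from level $h(x)-R$, we have $\nu(q,q')\le\nu(y,y')\le2\gamma/9$. Since $h(y)=h(y')$, the angles $\angle_y(o,y')$ and $\angle_{y'}(o,y)$ are at most $\pi/2$. Their cosines sum to $\nu(y,y')$, so $\omega(y,y')\le\frac\pi2\nu(y,y')\le\gamma$. The geodesic from $y$ to $y'$ projects into the tree $\pi_s(B(\pi_tx,R))$, so any finite sequence of points in order on $[q,q']$ has preimages in order on this geodesic. Now (i)--(iii) give $\kappa([q,q'])\le\gamma$.
\end{proof}

For the rest of the paper we set $\varepsilon=\min\{\theta/3,10^{-7}\}$, and \emph{slow} means $\varepsilon$-slow.

\section{Branching}\label{sec:branch}

\subsection{Fork trees}

Consider the infinite rooted tree in which the root has degree 1 and all other nodes have degree 3, with edges oriented away from the root. A \emph{fork tree} in $S_t$ is a locally injective map from this tree to $S_t$ which sends nodes to vertices, and sends each edge to a tight path $P$ such that $w(P)\le\theta$ and the last edge of $P$ is not the parent at the last vertex of $P$.

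The proof of the next lemma follows a fork tree through the critical levels. It uses ascending and descending links, as in the Morse theory of Bestvina and Brady~\cite{BB97}.

\begin{lemma}\label{lem:fork}
No regular sphere contains a fork tree.
\end{lemma}

\begin{proof}
We begin with some bounds that hold for any fork tree. At a node $m$ other than the root, one of the two outgoing paths does not start with the parent, so~\eqref{eq:w} gives $\alpha(m)\le\theta$. By~\eqref{eq:w} again, each path not starting at the root has curvature at most $2\theta$. Hence at a node of depth at least 2, the union of any two of the three incident paths has curvature at most $6\theta$.

We show that a fork tree just above a critical level $s>0$ gives one just below it. The modification is local, and is made simultaneously at all vertices $v$ of $X'$ of height $s$. Let $p$ be the direction of $[v,o]$ in the link of $v$. Let $U$ and $\Delta$ be the subgraphs of the link induced by the ascending and the descending edges of $X'$, respectively. The descending directions are the vertices at distance less than $\pi/2$ from $p$. By the convexity of $h$, all of $\Delta$ lies in the open ball of radius $\pi/2$ about $p$, which is a tree. Following geodesics to $p$ shows that $\Delta$ is connected, so $\Delta$ is a tree.

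Just above level $s$ the sphere contains a copy of $U$, and just below it contains a copy of $\Delta$ instead. The remaining edges of the link are the triangles whose middle vertex is $v$; call them \emph{mixed}. A mixed triangle is an edge of both spheres, attached to $U$ above and to $\Delta$ below. Its other end lies on its side opposite to $v$, which crosses level $s$. If its angle at $v$ is $\varphi$, then its weight increases by $\pi-\varphi$ as we go down.

A \emph{passage} is a tight path which enters $U$ by a mixed triangle, runs in $U$, and leaves by a mixed triangle. If its curvature is at most $6\theta$, these two triangles are distinct. Otherwise the passage would contain a closed path in $U$ of weight at least $2\pi$, which has curvature at least $\pi$ by~\eqref{eq:w}. We replace the part of the passage in $U$ by the path in $\Delta$ between the same two triangles. The result is tight. The old and new parts form, with the two mixed triangles, a locally injective closed path in the link, of some length $\lambda\ge2\pi$. The weight changes by $2\pi-\lambda\le0$.

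No path between two non-root nodes lies in $U$. Indeed, it would join two directions of edges of $X$, and its weight would exceed $10\theta$ by~\eqref{eq:gap}. So if a node of depth at least 2 lies at a vertex $u$ of $U$, its three paths leave $U$ by mixed triangles $\tau_1,\tau_2,\tau_3$. Any two of these exits form a passage of curvature at most $6\theta$, so the $\tau_i$ are distinct. We move the node to the median $u'$ of their three attaching vertices in $\Delta$, and reroute the three paths through $\Delta$. They leave $u'$ by distinct edges, so $u'$, like $u$, is the direction of an edge of $X$.

The old and new parts of the $i$th path form, with $\tau_i$, a locally injective path from $u$ to $u'$ in the link. Let $\lambda_i$ be its length. The weight of the $i$th path changes by $\pi-\lambda_i$. Let the two levels tend to $s$. By~\eqref{eq:w} and the continuity of $\alpha$, the curvature of the passage through $\tau_i$ and $\tau_j$ decreases in the limit by $\lambda_i+\lambda_j-2\pi$. As curvature is nonnegative, $0\le\lambda_i+\lambda_j-2\pi\le6\theta$ for all $i\ne j$. Therefore $|\lambda_i-\pi|\le6\theta$, and~\eqref{eq:gap} gives $\lambda_i=\pi$. So moving the node does not change any weight.

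It remains to check that the incoming path does not end with the parent at the new node. As the lower level tends to $s$, the angle $\alpha$ at the new node tends to the distance $\beta$ from $p$ to $u'$. Two of the three edges at the new node are not the parent, and their passage has curvature at most $6\theta$ in the limit, so $\beta\le3\theta$. If $\beta=0$ there is no parent. Otherwise, by~\eqref{eq:gap}, $[v,o]$ starts in the interior of a triangle $\sigma$ of $X$ adjacent to $u'$. The geodesics to $o$ from points close to $v$ also meet the interior of $\sigma$ near $v$, so the parent at the new node lies in $\sigma$. Suppose that the incoming path ends with it. Then the corresponding path of length $\pi$ in the link contains $p$ in its interior. It spans a small flat convex half-disc, with the old node on its diameter. The geodesic from the old node to $o$ meets the interior of this half-disc, so by convexity it starts inside it. Thus the incoming path ended with the parent at the old node, a contradiction.

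Discarding the first two generations of the tree and keeping one branch, we obtain a fork tree below level $s$. After finitely many steps we obtain a fork tree in a sphere close to $o$. This sphere is the link of $o$, in which a path between two non-root nodes has weight more than $10\theta$. This is a contradiction.
\end{proof}

\subsection{Ranks}

Fix a regular level $s$. A \emph{junction} of a subtree $Y$ of $S_s$ is a point of degree at least 3 in $Y$. A junction $m$ \emph{faces} another point $z$ of an ambient tree if $[m,z]$ does not start with the parent at $m$. A \emph{bridge} of $Y$ is an arc between two junctions of $Y$ that face each other.

Let $E_0$ be the set of edges of $S_s$. Let $E_{k+1}$ be the set of edges that lie on a bridge of some slow tree whose leaves are all interior points of edges in $E_k$. By induction, $E_{k+1}\subseteq E_k$.

\begin{lemma}\label{lem:rank}
The set $E_k$ is empty for large $k$.
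\end{lemma}

\begin{proof}
Otherwise $E_{k+1}=E_k\ne\emptyset$ for some $k$. Choose for each edge of $E_k$ a slow tree and a bridge as in the definition. Run along one of these bridges to its end. From there, follow two other branches of its tree to leaves. Each of the two leaves is interior to an edge of $E_k$, so we can continue in the same direction to the end of the bridge chosen for that edge. Repeat this indefinitely.

Each path between consecutive nodes has curvature at most $2\varepsilon$ and does not end with the parent. At a junction of a slow tree two branches are not the parent, so $2\alpha\le\varepsilon$ there. By~\eqref{eq:w} each path has weight at most $3\varepsilon\le\theta$. We have built a fork tree, contradicting Lemma~\ref{lem:fork}.
\end{proof}

The \emph{rank} of an interior point of an edge $e$ is the largest $k$ with $e\in E_k$. Vertices have rank $-1$.

\subsection{Slowly varying measures}

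A \emph{half-tree} of a tree $\T$ is a component of $\T\setminus\{z\}$, for some point $z$ called its \emph{base}. The final averaging in the next proof is the one used to show that trees have property~A~\cite{Yu00}.

\begin{lemma}\label{lem:measure}
Let $s$ be regular, let $R>0$, and let $n\ge2$ be an integer. To each $x$ with $h(x)\ge s+80nR/\varepsilon$ one can assign a finitely supported probability measure $\mu_x$ on $\pi_s(B(x,3nR))$ with the following property. For two such points with $d(x,y)\le R$, and for each half-tree $H$ of $\pi_s(B(x,4nR))$, we have $|\mu_x(H)-\mu_y(H)|\le4/n$.
\end{lemma}

\begin{proof}
Write $\bar x=\pi_sx$ and $Z_j(x)=\pi_s(B(x,jR))$. By Lemma~\ref{lem:ball}, $\T=Z_{4n}(x)$ is a slow tree. For $1\le j\le n$, let $Y_j(x)$ be the smallest closed subtree containing all points of $Z_{2n+j}(x)$ whose rank is at least the maximum rank in $Z_{2n-j}(x)$. These trees are nonempty and increase with $j$. If $d(x,y)\le R$ and $j<n$, then
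\begin{equation}\label{eq:inter}
Y_j(x)\subseteq Y_{j+1}(y)\quad\text{and}\quad Y_j(y)\subseteq Y_{j+1}(x).
\end{equation}
By the definition of rank, no bridge of $Y_j(x)$ contains a point of $Z_{2n-j}(x)$ that is interior to an edge.

We may consider only half-trees whose base is not a vertex, nor a leaf of one of the finitely many trees involved, nor $\bar x$ or $\bar y$. Indeed, every half-tree is an increasing union of these. For such a half-tree $H$, let $H^*$ be the other half-tree with the same base.

Fix $j$ and let $Y=Y_j(x)$. Call $H$ \emph{good} if $H$ meets $Y$ and no junction of $Y$ in $H^*$ faces the base of $H$. We have the following properties.
\begin{enumerate}[(i)]
\item A half-tree containing a good half-tree is good.
\item No three good half-trees are pairwise disjoint. Otherwise their median would be a junction of $Y$ outside all three, and it would face the base of one of them.
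\item If the base of $H$ lies in $Z_{2n-j}(x)$, then $H$ or $H^*$ is good. This is clear if $Y$ meets only one of them. If $Y$ meets both and neither is good, then the base lies on a bridge of $Y$.
\end{enumerate}
Define the \emph{value} of $H$ to be $0$ if $H$ is not good, $1/2$ if $H$ and $H^*$ are both good, and $1$ if only $H$ is good.

Consider the half-trees not containing $\bar x$. By (i), a half-tree of value 1 is not disjoint from any good half-tree, and the bases of the half-trees of value 1 fill an arc $[\bar x,p]$, possibly trivial. By (i) and (ii), the bases of those of value $1/2$ fill at most two arcs, which continue from $p$ in different directions. Put mass $1/2$ at the far end of each of these arcs, and the remaining mass at $p$. For the resulting measure $\mu_{x,j}$, the mass of $H$ equals its value whenever $\bar x\notin H$. By (iii), the same holds whenever the base of $H$ lies in $Z_{2n-j}(x)$. The measure $\mu_{x,j}$ depends only on $\bar x$ and $Y_j(x)$. Let $\mu_x=\frac1n\sum_j\mu_{x,j}$.

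Now let $d(x,y)\le R$. Replacing $H$ by $H^*$ if necessary, we may assume that $H$ contains neither $\bar x$ nor $\bar y$, or that its base lies in $[\bar x,\bar y]\subseteq Z_1(x)\cap Z_1(y)$. In both cases $\mu_{x,j}(H)$ and $\mu_{y,j}(H)$ are the values of $H$ for $Y_j(x)$ and $Y_j(y)$. The value is determined by four statements: whether $Y$ meets $H$, whether $Y$ has a junction in $H$ facing the base, and the same two for $H^*$. Each of them is monotone in $Y$. By~\eqref{eq:inter}, each distinguishes $Y_j(x)$ from $Y_j(y)$ for at most one $j$. The lemma follows.
\end{proof}

\section{Markings}\label{sec:mark}

\subsection{Rules}

Let $0<\delta<1$ be a number, to be fixed in the proof of Theorem~\ref{thm:marking}. The constants in the lemmas below do not depend on $\delta$. All spheres in this section are regular.

An arc in a sphere is \emph{bent} if it contains two points with $\nu\ge\delta$. It is \emph{$r$-large} if it is bent or has length at least $r$. By~\eqref{eq:mono}, an arc whose projection to a lower sphere contains an $r$-large arc is itself $r$-large. Moreover, an arc contains only finitely many $r$-large subarcs with disjoint interiors. This is because, for a short subarc inside a triangle, the value of $\nu$ at its ends is at most its turning angle.

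A \emph{rule with window $\rho$} on $S_t$ is a set of oriented arcs of length $\rho$. It \emph{selects} a point $q$ of an oriented arc $P$ if the subarc of $P$ of length $\rho$ starting at $q$ belongs to this set. A rule can also be regarded as having any larger window. It \emph{$r$-cuts} $P$ if $P$ has an $r$-large subarc $[q,q']$ such that $q$ is selected, no interior point of $[q,q']$ is selected, and $P$ continues for a length at least $\rho$ after $q'$.

An \emph{$(r,W)$-marking} is a rule with window $Wr$, whose selected points are called \emph{marks}, such that
\begin{enumerate}
\item[(M1)] on every arc, the subarc between two distinct marks is $r$-large, and
\item[(M2)] every slow arc of length $2Wr$ contains a mark.
\end{enumerate}
The goal of this section is the following result.

\begin{thm}\label{thm:marking}
There are constants $W$ and $\delta$ such that every regular sphere has an $(r,W)$-marking for every $r>0$.
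\end{thm}

We start with three simple lemmas. The first uses a greedy selection, as in the marker lemmas of symbolic dynamics~\cite{Kr82}.

\begin{lemma}\label{lem:merge}
Suppose that there are $N$ rules with window at most $4r$, and that every slow arc of length $L'r$ is $r$-cut by one of them. Then there is an $(r,W)$-marking for each $W\ge L'+N+5$.
\end{lemma}

\begin{proof}
On a given arc, let $A_i$ be the set of points $q$ selected by rule $i$ such that the subarc from $q$ to each later point selected by rule $i$ is $r$-large. Let $M_1=A_1$. Obtain $M_i$ from $M_{i-1}$ by adding the points of $A_i$ which are not followed within length $r$ by a point of $M_{i-1}$. A mark is a point $q\in M_N$ such that the subarc from $q$ to each later point of $M_N$ is $r$-large. Each step looks a further length $r$ ahead, so a window of $(N+5)r$ suffices. Clearly (M1) holds.

On a slow arc of length $2Wr$, some $A_i$ has a point within length $L'r$ of the start. So $M_N$ has a point within length $(L'+1)r$ of the start. If a point of $M_N$ is not a mark, then it is followed within length $r$ by a point of $M_N$ which was added at a strictly later step. So we reach a mark within length $(L'+N)r$ of the start, and (M2) holds.
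\end{proof}

\begin{lemma}\label{lem:refine}
Given an $(r,W)$-marking with $W\ge1$, there is a rule with window $3Wr$ such that the following holds on slow arcs. The rule satisfies (M1), and it selects a point in every subarc of length $2r$ which is followed by a length at least $3Wr$.
\end{lemma}

\begin{proof}
Let $m$ be the first mark strictly after $q$. On a slow arc it exists within length $(W+1)r$. Select $q$ if $\ell(q,m)$ is a multiple of $r$, or if $q$ is a mark and $\ell(q,m)<r$. Both properties follow directly.
\end{proof}

We call the points selected by this rule \emph{refined marks}.

\begin{lemma}\label{lem:osc}
Let $g$ be a real function on the arcs of length $4r$ of $S_t$. For a point $q$ of an arc $P$, write $g(q)$ for its value on the subarc starting at $q$. There is a rule with window $4r$ which $r$-cuts $P$ whenever $P$ has a subarc on which $g$ is within $r/10$ of a 1-Lipschitz function $G$ that varies by at least $8r$.
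\end{lemma}

\begin{proof}
Let $\Omega\subseteq S_t$ be a finite set meeting every arc of length $r/10$. Select $q$ if $q\in\Omega$ and $g(q)\in[0,r]+4r\mathbb Z$. Along the subarc, $G$ is congruent to $r/2$ modulo $4r$ at some point, and to $5r/2$ at a later point $q'$. A point is selected within length $r/10$ after the former, and none is selected within length $r$ before $q'$. Take for $q$ the last selected point before $q'$.
\end{proof}

\subsection{Lifting a marking}

We now transfer a marking to a higher sphere. A short arc of the higher sphere does not see a whole window of the marking. However, the measures of Lemma~\ref{lem:measure} tell us how to extend its projection. This is why the new windows do not depend on $W$. We set $L=10^6$.

\begin{lemma}\label{lem:lift}
For each $W\ge1$ there is a number $D$, depending only on $W$ and $\varepsilon$, with the following property. If $S_s$ has an $(r,W)$-marking and $t\ge s+Dr$, then there are eight rules with window $4r$ on $S_t$ such that the following holds. Let $Q$ be an arc of $S_t$ of length $Lr$, whose ends project to points at distance at least $(L-1)r$ in the tree $\pi_s(Q)$. Then one of the rules $r$-cuts $Q$.
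\end{lemma}

\begin{proof}
Let $\eta=1/(10^4+30W)$, let $n=\lceil4/\eta\rceil$, and let $D=80nL/\varepsilon$. Let $\mu_q$, for $q\in S_t$, be the measures given by Lemma~\ref{lem:measure} with $R=Lr$. Write $\bar q=\pi_sq$.

For a half-tree $H$ with base $z$ and a point $y\in H$, let $H_y$ be the set consisting of $y$ and the points that $y$ separates from $z$. The \emph{$\lambda$-ray} of a measure $\mu$ in $H$ consists of $z$ and all $y\in H$ with $\mu(H_y)\ge\lambda$. If $\mu(H)<2\lambda$, then it is an arc starting at $z$.

\smallskip\noindent\emph{The rules.}
Consider an arc of $S_t$ of length $4r$, from $q$ to $q^+$. Let $z(q)$ be the point of $[\bar q,\bar q^+]$ at distance $2r$ from $\bar q$. (If $\ell(\bar q,\bar q^+)\le2r$, the definitions below can be made arbitrarily.) Let $H^+(q)$ and $H^-(q)$ be the half-trees with base $z(q)$ that contain $\bar q^+$ and $\bar q$, respectively. For each $\lambda\in\{0.35,0.52\}$ we define four rules.
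\begin{itemize}
\item The \emph{forward rule} selects $q$ if $\bar q$ is a refined mark of the arc formed by $[\bar q,z(q)]$ followed by the $\lambda$-ray of $\mu_q$ in $H^+(q)$.
\item The \emph{backward rule} selects $q$ if $\bar q$ is a refined mark of the $\lambda$-ray of $\mu_q$ in $H^-(q)$.
\item The other two rules are given by Lemma~\ref{lem:osc} for the functions
\[
g^\pm(q)=\int_{H^\pm(q)}\max\{0,\ \mu_q(H^\pm(q)_y)-\lambda-0.02\}\,dy,
\]
where we integrate with respect to length.
\end{itemize}
The first two rules do not select $q$ if the ray in question is not an arc.

\smallskip\noindent\emph{Choice of a direction.}
Let $Q$ be as in the statement, starting at $q_0$. We work in the slow tree $\pi_s(B(q_0,4nR))$ and put $\mu=\mu_{q_0}$. For $q\in Q$, the measures $\mu_q$ and $\mu$ differ by at most $\eta<0.01$ on half-trees and their complements.

Let $P$ be the arc between the projections of the ends of $Q$. Parametrise $P$ and $Q$ by length. Let $q$ have parameter $\xi$, and let $\bar q$ be at distance $b$ from $P$, with nearest point of parameter $u$. Comparing with the lengths of the two parts of $Q$ gives $u+b\le\xi$ and $u-b\ge\xi-r$. In particular $b\le r/2$. Applying this also to $q^+$, we see that $z(q)$ lies on $P$ and has parameter $u-b+2r\in[\xi+r,\xi+2r]$. This parameter is a 1-Lipschitz function of $\xi$. The half-trees $H^+(q)$ and $H^-(q)$ point forward and backward along $P$.

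Push $\mu$ to $P$ by the nearest point projection. Choose a closed subarc $I$ of $P$ of length $1000r$, at distance at least $10r$ from the ends of $P$, which receives mass at most $0.01$. One of the two components of $P\setminus I$ receives mass $p\ge0.49$. Call the direction of $P$ towards this component \emph{heavy}. Let $\lambda=0.35$ if $p\le0.65$, and $\lambda=0.52$ otherwise. Then $p\ge\lambda+0.12$. Also, a half-tree which is based in $I$ and points in the heavy direction has mass less than $2\lambda$, for $\mu$ and for every $\mu_q$.

Let $A$ be the $(\lambda+0.01)$-ray of $\mu$ that starts at one end of $I$ and runs through $I$ in the heavy direction. Let $Q'$ be the subarc of $Q$ whose parameters lie in $I$ at distance at least $3r$ from its ends. For $q\in Q'$, both $z(q)$ and the point of $P$ nearest to $\bar q$ are interior to $I$.

\smallskip\noindent\emph{Case 1: $A$ extends less than $3Wr$ beyond $I$.}
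Let $g$ be the function $g^\pm$ for the heavy direction. Define $G$ by the same formula, with $\mu$ in place of $\mu_q$. For $q\in Q'$ both integrands vanish outside $A$, so $|g-G|\le\eta(1000+3W)r=r/10$. The number $G(q)$ is a monotone function of $z(q)\in I$, with slope between $0.1$ and $1$ in absolute value. So $G$ is 1-Lipschitz on $Q'$ and varies by more than $8r$. By Lemma~\ref{lem:osc}, $Q$ is $r$-cut.

\smallskip\noindent\emph{Case 2: $A$ extends at least $3Wr$ beyond $I$.}
For $q\in Q'$, the $\lambda$-ray of $\mu_q$ from $z(q)$ in the heavy direction is an arc containing the rest of $A$. Consider the forward or the backward rule, according to the heavy direction. In the forward case, $q\in Q'$ is selected if and only if $\bar q$ is a refined mark of the arc from $\bar q$ to the far end of $A$. In the backward case, it is selected if and only if $\bar q$ is a refined mark of $A$. In both cases the selected points of $Q'$ form the preimage of a finite set, since the tree has finitely many leaves.

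By Lemma~\ref{lem:refine}, there are two refined marks $m_1,m_2$ of $A$ in the middle third of $I$, in this order on $P$. Let $q'$ be the first point of $Q'$ with $\bar q'=m_2$. Some earlier point of $Q'$ projects to $m_1$, so there is a last selected point $q$ before $q'$, and $\bar q\ne m_2$. The points $\bar q$ and $m_2$ are refined marks of one arc: this is $A$ in the backward case, and the arc from $\bar q$ to the far end of $A$ in the forward case. Hence $[\bar q,m_2]$ is $r$-large, and so is $[q,q']$. Thus $Q$ is $r$-cut.
\end{proof}

\subsection{Existence of markings}

\begin{proof}[Proof of Theorem~\ref{thm:marking}]
Let $W=\max\{L+26,\,20c+12\}$, with $c$ as in Lemma~\ref{lem:small}. Let $D$ be given by Lemma~\ref{lem:lift}. Let $\Lambda\ge2L(D+1)$ be an integer multiple of $L$, and set $\delta=1/(32L\Lambda(D+1))$.

Assume first that $r\le1/(8c)$. By Lemma~\ref{lem:straight}, a slow arc of length $20cr$ has diameter more than $8cr$. So one of the functions $f_i$ of Lemma~\ref{lem:small} varies by at least $8r$ along it. By Lemma~\ref{lem:osc}, three rules suffice to $r$-cut all slow arcs of length $(20c+4)r$, and Lemma~\ref{lem:merge} gives the marking.

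For larger $r$ we put $r'=r/\Lambda$. By induction on the scale, we may assume that all regular spheres have $(r',W)$-markings. By a second induction, on $\lceil t/r\rceil$, we may assume that all regular spheres $S_s$ with $s\le t-r$ have $(r,W)$-markings. We use at most 17 rules on $S_t$.
\begin{enumerate}[(a)]
\item If $t>(D+1)r$, choose a regular $s$ with $Dr\le t-s\le(D+1)r$, and take the eight rules of Lemma~\ref{lem:lift} at scale $r$.
\item If $t>(D+1)r'$, choose a regular $s'$ with $Dr'\le t-s'\le(D+1)r'$, and take the eight rules of Lemma~\ref{lem:lift} at scale $r'$.
\item Let $b=r'/4$, and let $\Omega\subseteq S_t$ be a finite set meeting every arc of length $b$. Select $q$ if $q\in\Omega$ and the subarc of length $2b$ starting at $q$ is bent.
\end{enumerate}
By Lemma~\ref{lem:merge}, it is enough to show that one of these rules $r$-cuts any given slow arc $P$ of length $(L+4)r$. Parametrise $P$ by length, and let $P_1$ and $P_2$ be the subarcs with parameters in $[r,(L+1)r]$ and $[(L+2)r,(L+3)r]$.

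\smallskip\noindent\emph{Case 1: no subarc of $P_1$ of length $b$ is bent.}
By Lemma~\ref{lem:straight}, the ends of such a subarc are at distance at least $(1-\varepsilon^2)b$. Inequality~\eqref{eq:survive} with lower level $0$ gives $t\delta\ge(1-\varepsilon^2)b$, so the rules in (a) are defined. By~\eqref{eq:survive} again, the ends project to points of $S_s$ at distance at least
\[
(1-\varepsilon^2)b-\delta(D+1)r\ge b-\gamma,\qquad\text{where }\gamma=b/(4L).
\]
Divide $P_1$ into $k=2Lr/b$ pieces of length $b/2$, and join the projections of consecutive division points in the tree $\pi_s(P_1)$. Each of the resulting arcs has length between $b/2-\gamma$ and $b/2$, and consecutive arcs overlap in length at most $\gamma/2$. So the ends of $P_1$ project to points at distance at least $k(b/2-2\gamma)=(L-1)r$ in this tree. Hence a rule from (a) $r$-cuts $P_1$.

\smallskip\noindent\emph{Case 2: every subarc of $P_2$ of length $r'$ is bent.}
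Since $P$ is slow, \eqref{eq:survive} gives $t\varepsilon\ge(1-\varepsilon^2)r$, so the rules in (b) are defined. The ends of $P_2$ project to points of $S_{s'}$ whose distance in $X$ is at least $(1-\varepsilon^2)r-\varepsilon(D+1)r'\ge(1-1/L)r$. Divide $P_2$ into $\Lambda/L$ pieces of length $Lr'$. By the triangle inequality, the ends of some piece project to points at distance at least $(L-1)r'$. So a rule from (b) $r'$-cuts this piece. Every $r'$-large subarc of $P_2$ is bent, so this rule also $r$-cuts $P$.

\smallskip\noindent\emph{Case 3: $P_1$ has a bent subarc of length $b$, and $P_2$ has a subarc $J$ of length $r'=4b$ which is not bent.}
Rule (c) selects a point at most $b$ before the bent subarc, and it selects no point of the first half of $J$. Let $q$ be the last selected point before $J$. The subarc of length $2b$ starting at $q$ is bent and contains no other selected point. So rule (c) $r$-cuts $P$.
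\end{proof}

\section{Covering the spheres}\label{sec:cover}

We can now prove Theorem~\ref{thm:spheres}. If the measure $\mu_x$ has much of its mass far away in one direction, then we label $x$ with marks in that direction. Otherwise $\mu_x$ has a centre which moves very slowly with $x$, and we use a cover at a smaller scale.

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
We prove the statement for regular $t$. Assume first that $r\le1/(6c)$. Cover $\R^3$ by the products of intervals $[4kr-r,\,4kr+5r]$, $k\in\mathbb Z$. Take the path components of their preimages under $(f_0,f_1,f_2)$. These sets have diameter at most $6cr$ by Lemma~\ref{lem:small}, each point of $X$ lies in at most 8 of them, and each ball of radius $r$ lies in one of them. Their intersections with $S_t$ form the required cover. For larger $r$, we may therefore assume by induction that the statement holds for $r/2$.

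\smallskip\noindent\emph{Setting.}
Let $W$ and $\delta$ be as in Theorem~\ref{thm:marking}. Set $K=1000Wr$, $\eta=1/(3\cdot10^6W)$, $n=\lceil4/\eta\rceil$ and $D'=80n/\min\{\varepsilon,\delta/2\}$. We take $C=\max\{6c,\,4000W+4D'+4\}$. If $t\le(D'+1)r$, then the single set $S_t$ is a suitable cover.

Otherwise choose a regular $s$ with $D'r\le t-s\le(D'+1)r$. Let $\mathcal U$ be a cover of $S_s$ for the scale $r/2$. For each $m\in S_s$ choose $U(m)\in\mathcal U$ containing $B(m,r/2)\cap S_s$. For $x\in S_t$, write $\bar x=\pi_sx$, and let $\mu_x$ be given by Lemma~\ref{lem:measure} with $R=r$. Below, $x'$ always denotes a point of $S_t$ with $d(x,x')\le r$, and we work in the tree $\T=\pi_s(B(x,4nr))$. Note that $\ell(\bar x,\bar x')\le r$. By Lemma~\ref{lem:ball}, $\T$ is slow and contains no bent arc.

For distinct $b,y\in\T$, let $\T^b_y$ consist of $y$ and the points that $y$ separates from $b$. Define
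\[
u(x)=\sup_{y\ne\bar x}\ \min\{\mu_x(\T^{\bar x}_y),\ \ell(\bar x,y)/K\},
\]
with $u(x)=0$ if $\T$ is a point. If $\ell(\bar x,y)>r$, then $\T^{\bar x}_y=\T^{\bar x'}_y$. Hence $|u(x)-u(x')|\le0.001$.

\smallskip\noindent\emph{Centres.}
Suppose that $u(x)\le0.44$. Let $J$ be the set of points $z$ such that all half-trees with base $z$ have $\mu_x$-mass at most $0.55$. This is a nonempty subtree, and it is an arc or a point because $3\cdot0.45>1$. For $z\in J\setminus\{\bar x\}$ we have $\mu_x(\T_z^{\bar x})\ge0.45$, so $J$ lies within distance $0.44K$ of $\bar x$.

Let $\psi$ be equal to $0$ on $[0,0.45]$, equal to $1$ on $[0.55,1]$, and linear in between. Set
\[
\Phi_x(b)=\int_\T\psi(\mu_x(\T^b_y))\,dy.
\]
Identify $J$ with $[0,\ell(J)]$, and let $F(y)=\psi(\mu_x(\T^0_y))$ for $y\in J$. The \emph{centre} $x^*$ is the point $\int_JF$ of $J$. Suppose that $b_0$ is the point of $J$ nearest to $b$. Using $\psi(1-p)=1-\psi(p)$, we get
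\[
\Phi_x(b)=\ell(b,b_0)+\int_{b_0}^{\ell(J)}F+\int_0^{b_0}(1-F)\ \ge\ \ell(b,x^*),
\]
with equality if $b$ is an end of $J$.

Suppose that also $u(x')\le0.44$, and let $J'$ be the corresponding arc. Choose an end $b$ of $J$ such that $x^*\in[b,x'^*]$. The integrands of $\Phi_x(b)$ and $\Phi_{x'}(b)$ differ by at most $10\eta$. They vanish outside the union of $J$, $J'$ and the arc from $b$ to $J'$, which has length at most $3K$. Therefore
\begin{equation}\label{eq:centre}
\ell(x^*,x'^*)\le\Phi_{x'}(b)-\Phi_x(b)\le30\eta K=r/100.
\end{equation}

\smallskip\noindent\emph{Labels.}
For $\rho\in\{10r,r/10\}$, fix a $(\rho,W)$-marking of $S_s$. On an arc of $\T$, consecutive refined marks are between $\rho$ and $2\rho$ apart, since no arc of $\T$ is bent. Consider an arc of $\T$ of length at least $K/10$. A \emph{$\rho$-label} of this arc is the first refined mark at distance at least $\xi$ from its start, for some $\xi\in[\rho/2,\rho]$. The arc has at most two $\rho$-labels, and they lie within $3\rho$ of its start.

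Let $E(x)$ be the set of points $y$ with $\ell(\bar x,y)=0.35K$ and $\mu_x(\T^{\bar x}_y)>1/3$. It has at most two elements. The \emph{coarse labels} of $x$ are the $10r$-labels of the arcs from $\bar x$ to the points of $E(x)$. If $u(x)\le0.44$, the \emph{fine labels} of $x$ are the $(r/10)$-labels of those arcs from $x^*$ to the points of $E(x)\cup\{\bar x\}$ which have length at least $K/10$. So $x$ has at most four coarse labels and at most six fine labels. For each fine label $m$ we have $x^*\in U(m)$.

We claim that if $u(x)\ge0.37$, then all the points $x'$ have a common coarse label, and that if moreover $u(x)\le0.41$, then they have a common fine label. Take $y$ with $\mu_x(\T^{\bar x}_y)>0.36$ and $\ell(\bar x,y)>0.36K$. Then each $E(x')$ contains a point $e(x')$ of $[\bar x',y]$, and $\ell(e(x),e(x'))\le r$. If we move the start of a long arc by at most $\rho/10$ and its end by at most $r$, then the $\rho$-label given by $\xi=3\rho/4$ remains a $\rho$-label, because refined marks have window $3W\rho$. Applied to $[\bar x,e(x)]$, this gives a common coarse label. One of the arcs $[x^*,\bar x]$ and $[x^*,e(x)]$ has length at least $0.17K$, and by~\eqref{eq:centre} it gives a common fine label. This proves the claim.

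\smallskip\noindent\emph{The cover.}
For $U\in\mathcal U$, let $\widehat U$ be the set of $x\in S_t$ such that
\begin{itemize}
\item $u(x)\le0.38$ and $x^*\in U$, or
\item $u(x)\le0.42$ and $U=U(m)$ for some fine label $m$ of $x$.
\end{itemize}
For $m\in S_s$, let $V_m$ be the set of $x\in S_t$ such that $u(x)\ge0.39$ and $m$ is a coarse label of $x$. We check that the sets $\widehat U$ and $V_m$ have the required properties.

If $x\in\widehat U$, then $x^*\in U$. So a point with $u(x)\le0.38$ lies in at most 10 of the sets. Any other point lies in at most $6+4=10$ of them.

If $u(x)\le0.37$, then by~\eqref{eq:centre} the set $B(x,r)\cap S_t$ is contained in $\widehat U$ for $U=U(x^*)$. If $0.37\le u(x)\le0.41$, it is contained in $\widehat U$ for $U=U(m)$, where $m$ is a common fine label. If $u(x)\ge0.41$, it is contained in $V_m$, where $m$ is a common coarse label.

Finally, $V_m$ has diameter at most $60r+2(D'+1)r\le Cr$, and $\widehat U$ has diameter at most $Cr/2+2K+2(D'+1)r\le Cr$. This completes the induction.
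\end{proof}

\section{Conclusion and open problems}\label{sec:ccl}

The bound 10 in Theorem~\ref{thm:main} comes from the count of labels in Section~\ref{sec:cover}, and we do not expect it to be optimal. The Euclidean plane shows that it cannot be less than 2.

\begin{qn}
Does every two-dimensional CAT(0) complex with finitely many shapes have Assouad--Nagata dimension at most 2?
\end{qn}

By Theorem~\ref{thm:bdlm}, it would be enough to replace 10 by 2 in Theorem~\ref{thm:spheres}.

\smallskip

We used the finiteness of the set of shapes only in Lemmas~\ref{lem:small} and~\ref{lem:fork}. On the other hand, we used throughout that spheres are graphs, and the proof gives nothing in higher dimensions.

\begin{qn}
Does every CAT(0) complex with finitely many shapes have finite Assouad--Nagata dimension?
\end{qn}

\begin{thebibliography}{99}

\bibitem{As82} P. Assouad, \emph{Sur la distance de Nagata}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{294} (1982), 31--34.

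\bibitem{BB97} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997), 445--470.

\bibitem{BCGO} M. Blufstein, V. Chepoi, H. Gui and D. Osajda, \emph{Assouad--Nagata dimension of systolic complexes with almost flat intervals}, arXiv:2611.05763.

\bibitem{BBEGPS} M. Bonamy, N. Bousquet, L. Esperet, C. Groenland, F. Pirot and A. Scott, \emph{Surfaces have (asymptotic) dimension 2}, arXiv:2007.03582.

\bibitem{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BDLM} N. Brodskiy, J. Dydak, M. Levin and A. Mitra, \emph{A Hurewicz theorem for the Assouad--Nagata dimension}, J. Lond. Math. Soc. \textbf{77} (2008), 741--756.

\bibitem{DJ99} A. Dranishnikov and T. Januszkiewicz, \emph{Every Coxeter group acts amenably on a compact space}, Topology Proc. \textbf{24} (1999), 135--141.

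\bibitem{DS09} J. Dymara and T. Schick, \emph{Buildings have finite asymptotic dimension}, Russ. J. Math. Phys. \textbf{16} (2009), 409--412.

\bibitem{FP21} K. Fujiwara and P. Papasoglu, \emph{Asymptotic dimension of planes and planar graphs}, Trans. Amer. Math. Soc. \textbf{374} (2021), 8887--8901.

\bibitem{Gal08} \'S. R. Gal, \emph{Asymptotic dimension and uniform embeddings}, Groups Geom. Dyn. \textbf{2} (2008), 63--84.

\bibitem{Gr93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol.~2, Cambridge University Press, 1993.

\bibitem{HO18} N. Hoda and D. Osajda, \emph{Two-dimensional systolic complexes satisfy property A}, Internat. J. Algebra Comput. \textbf{28} (2018), 1247--1254.

\bibitem{JL22} M. J\o rgensen and U. Lang, \emph{Geodesic spaces of low Nagata dimension}, Ann. Fenn. Math. \textbf{47} (2022), 83--88.

\bibitem{Kr82} W. Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 195--202.

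\bibitem{LS05} U. Lang and T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005), no.~58, 3625--3655.

\bibitem{Now07} P. W. Nowak, \emph{On exactness and isoperimetric profiles of discrete groups}, J. Funct. Anal. \textbf{243} (2007), 323--344.

\bibitem{PS26} P. Papasoglu and E. Swenson, \emph{Asymptotic dimension of 3-dimensional CAT(0) manifolds}, arXiv:2609.01819.

\bibitem{Wi11} R. Willett, \emph{Property A and graphs with large girth}, J. Topol. Anal. \textbf{3} (2011), 377--384.

\bibitem{Wr12} N. Wright, \emph{Finite asymptotic dimension for CAT(0) cube complexes}, Geom. Topol. \textbf{16} (2012), 527--554.

\bibitem{Yu00} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000), 201--240.

\end{thebibliography}

\end{document}
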